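\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\val}{\operatorname{val}}

\title{Irrationality of very ample divisors in fivefolds}
\author{Claude}
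\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth very ample divisor $X$ in a smooth complex projective fivefold $Y$ is irrational whenever $K_Y+2X$ is ample, with no generality assumption on $X$ or $Y$. The proof combines the theory of atoms of Katzarkov--Kontsevich--Pantev--Yu with the symmetry of quantum cohomology under the orthogonal group of the vanishing cohomology.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{theory of atoms} of Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY} obstructs rationality by splitting the quantum connection along the eigenvalues of Euler multiplication. By Iritani's theorem~\cite{IriBlowup}, a blowup adds only pieces that come from its centre. In dimension four, this has proved the irrationality of very general cubics~\cite{KKPY}, Gushel--Mukai fourfolds~\cite{BMP}, and members of several of K\"uchle's families~\cite{BFGMP,ACGGKM,Fay}. Closest to the present paper are the monodromy criterion for hyperplane sections of Benedetti--Fay--Gu\'er\'e--Manivel--Perrin~\cite{BFGMP}, and the criterion of Carazolli--Cavenaghi--Katzarkov--Kontsevich--Martins~\cite{CCKKM}, which uses exponents of the quantum connection.

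These criteria impose conditions on the Hodge structure. A special fourfold has extra Hodge classes, and each gives a direction in which a piece of the connection might split. Middle cohomology causes no such difficulty in odd dimension, where results on all smooth members of a family are available~\cite{Cai,CKPZ,CKK}. In dimension four the difficulty is real: cubics, and divisors of bidegree $(2,2)$ in $\PP^2\times\PP^3$~\cite{HPT}, have smooth rational members although the very general member is irrational.

This leaves the question of which families of hyperplane sections of fivefolds contain no rational member at all. We give a criterion that applies to an arbitrary fivefold.

\begin{mainthm}
Let $Y$ be a smooth complex projective fivefold, and let $X\subset Y$ be a smooth very ample divisor. If $K_Y+2X$ is ample, then $X$ is irrational, and so is every smooth projective deformation of $X$.
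\end{mainthm}

\begin{corollary}\label{cor:examples}
Every smooth fourfold of one of the following types is irrational.
\begin{enumerate}
\item A section of any smooth fivefold $Y\subset\PP^N$ by a hypersurface of degree $d\ge3$, unless $Y$ is a linear space and $d=3$.
\item A complete intersection of type $(1,3)$ or $(2,2)$ in $\Gr(2,5)$, $(1^5,2)$ in the spinor tenfold, $(1^3,2)$ in $\Gr(2,6)$, $(1,2)$ in $\operatorname{LGr}(3,6)$, or $(2)$ in the adjoint variety of $G_2$.
\item A hypersurface of multidegree $(d_i)$ in $\prod_i\PP^{n_i}$, where $\sum n_i=5$ and $2d_i>n_i+1$ for all $i$.
\end{enumerate}
\end{corollary}

\begin{remark}
Ampleness cannot be weakened to nefness: $K_Y+2X$ is nef in both of the families with rational members mentioned above. We make no claim about stable rationality. For hypersurfaces in projective space, the threshold agrees with the one predicted by the conjectural bound on spectral dimension in~\cite{CKK}. We do not use that conjecture.
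\end{remark}

The proof has two parts. First, quantum cohomology is equivariant for the orthogonal group of the vanishing cohomology, an observation that underlies Hu's symmetric reduction of the WDVV equations~\cite{Hu}. We deduce that a factor containing three independent invariant classes cannot split in the vanishing directions (Proposition~\ref{prop:nosplit}). Second, we use the quantum Lefschetz theorem to find such a factor with an exponent congruent modulo $\ZZ$ to the nef value of $(Y,X)$ (Propositions~\ref{prop:rank} and~\ref{prop:exponent}). This value lies strictly between $1$ and $2$, whereas factors of this size coming from surfaces have integral exponents.

\section{Blocks of the quantum connection}

We work over $\CC$. For a connected smooth projective variety $V$, let $H(V)$ be its even cohomology, with Poincar\'e pairing $(\ ,\ )$. Fix a basis $\phi_a\in H^{2|a|}(V)$ with $\phi_0=1$, and write
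\[
t=\sum_a t_a\phi_a=t_0+t^{(2)}+t',\qquad t^{(2)}\in H^2(V),\quad t'\in H^{\ge4}(V).
\]
Curve classes $\beta$ are taken modulo torsion. Set $\deg Q^\beta=c_1(V)\cdot\beta$ and $\deg t_a=1-|a|$. Let $R'_V$ be the ring of finite sums of homogeneous series
\[
\sum_{\beta\text{ effective}}Q^\beta e^{\beta\cdot t^{(2)}}g_\beta(t').
\]
Each $g_\beta$ is a polynomial, by homogeneity. The ring $R_V=R'_V[t_0]$ is a domain, stable under $\partial_a=\partial/\partial t_a$, over which the big quantum product $\star$ is defined. Put
\[
\Eu=c_1(V)+\sum_a(1-|a|)t_a\phi_a,\qquad
\nabla=z\partial_z-z^{-1}\Eu\star{}+\mu,
\]
where $\mu\phi_a=(|a|-\frac12\dim V)\phi_a$. Flatness of the quantum connection gives
\begin{equation}\label{eq:flat}
\partial_a(\Eu\star)=\phi_a\star{}+[\phi_a\star,\mu].
\end{equation}

We also restrict these structures to graded subspaces $U\subset H(V)$ that contain $1$ and $c_1(V)$ and are closed under $\star$ for $t\in U$. A \emph{character} is an algebra homomorphism to the coefficient field.

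\begin{lemma}[Characters and eigenvalues]\label{lem:char}
Let $K$ be an algebraically closed coefficient field to which the derivations $\partial_a$, for $\phi_a\in U$, extend. Every character $\lambda$ of $U\otimes K$ satisfies $\partial_a\lambda(\Eu)=\lambda(\phi_a)$. Hence the local factors of $U\otimes K$ are the generalized eigenspaces of $\Eu\star$.
\end{lemma}

\begin{proof}
Let $P$ be the projector onto the local factor of $\lambda$, and let $m$ be its rank. Then $m\lambda(\gamma)=\Tr(P\circ\gamma\star)$ for all $\gamma$. The operator $\partial_aP$ exchanges the image and kernel of $P$, so $\Tr(\partial_aP\circ\Eu\star)=0$. The commutator in~\eqref{eq:flat} also contributes zero trace, because $P$ commutes with $\phi_a\star$. This proves the formula, which shows that $\lambda(\Eu)$ determines $\lambda$.
\end{proof}

We use the formal splitting lemma~\cite[\S11]{Wasow} over a coefficient ring $O$ that is a field or a power series ring over a field. Suppose that $U\otimes O$ is a sum of $\Eu\star$-stable summands whose characteristic polynomials are pairwise coprime modulo the maximal ideal. Then this decomposition lifts uniquely to a $z\nabla$-stable decomposition of $U\otimes O[[z]]$.

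\begin{definition}[Blocks]
Over an algebraically closed field, the \emph{blocks} of $\nabla$ are the summands lifting the generalized eigenspaces of $\Eu\star$. For a block $B$ with eigenvalue $u$, put $\nabla_B=\nabla+u/z$. We call $B$ \emph{unipotent} if
\begin{equation}\label{eq:unip}
\prod_{j=-1}^{n}(\nabla_B-j)^3\,B\subset z^nB\qquad\text{for all }n\ge0.
\end{equation}
Let $b(V)$ be the number of blocks of $H(V)$, over an algebraic closure of $\operatorname{Frac}R_V$, that have rank at least three and are not unipotent.
\end{definition}

For each $n$, condition~\eqref{eq:unip} is a linear condition on a finite jet in $z$. It is therefore unchanged by extension of the coefficient field. Changing the value of $t_0$ shifts the eigenvalues and leaves each $\nabla_B$ unchanged. Since $b(V)$ depends only on Gromov--Witten invariants, it is constant in smooth projective families.

\section{Very ample divisors in fivefolds}\label{sec:geometry}

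From now on $\iota\colon X\hookrightarrow Y$ is as in Theorem~\ref{thm:main}, and $D$ is the class of $X$. Rational connectedness is deformation invariant~\cite[IV.3.11]{Kollar}, so we may and do assume that \emph{$X$ is rationally connected}. Then $h^{p,0}(X)=0$ for $p>0$, and $h^{2,0}(Y)=0$.

\subsection{The nef value}
Let $\tau$ be the least real number for which $K_Y+\tau D$ is nef. The class $K_X=(K_Y+D)|_X$ is not nef, and $K_Y+2D$ is ample. By the rationality and cone theorems,
\begin{equation}\label{eq:tau}
1<\tau=r/d<2,\qquad \gcd(r,d)=1,
\end{equation}
for positive integers $r,d$, and $K_Y+\tau D$ vanishes on some extremal ray. Note that $r\ge3$.

\subsection{Ambient and vanishing cohomology}
The Lefschetz theorems give $H_2(X,\ZZ)=H_2(Y,\ZZ)$ and an orthogonal decomposition
\[
H(X)=A\oplus T,\qquad A=\iota^*H(Y),\qquad T=\ker\bigl(\iota_*\colon H^4(X)\to H^6(Y)\bigr).
\]
Writing $b_i=b_i(Y)$, we have
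\begin{equation}\label{eq:dims}
\dim H(Y)=2(1+b_2+b_4),\qquad \dim\ker(\iota^*|_{H(Y)})=b_4.
\end{equation}

\begin{proposition}[Orthogonal symmetry]\label{prop:monodromy}
We have $\dim T\ge3$, and the genus-zero potential of $X$ on $A\oplus T$ is invariant under $\mathrm O(T)$.
\end{proposition}

\begin{proof}
Let $W\subset X$ be a smooth hyperplane section. Its canonical class is ample, so $\chi(K_W)=K_W\cdot c_2(W)/24>0$ by the Miyaoka--Yau inequality. As $h^{1,0}(W)=0$, this gives $H^0(K_W)\ne0$. Sections lift to $X$ because $H^1(K_X)=0$, and then to $Y$ by Kodaira vanishing. Choose $0\ne\omega\in H^0(K_Y+2D)$.

A free line has anticanonical degree at least two, so $Y$ is not covered by lines. Its dual variety is therefore a hypersurface. Choose a Lefschetz pencil $f_s=f-sg$ such that $\{f=0\}$ has its node at a point where neither $\omega$ nor $g$ vanishes. The residue of $\omega/f_s^2$ lies in $F^3$ of the vanishing cohomology of $\{f_s=0\}$. Its period on the vanishing cycle is the derivative of the period of the local residue of $\omega/(gf_s)$. The latter period is $cs^{3/2}(1+O(s))$ with $c\ne0$. Hence $T^{3,1}\ne0$.

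The real intersection form is negative on the real part of $T^{3,1}\oplus T^{1,3}$, and a vanishing cycle has square $2$. Thus the form is indefinite and $\dim T\ge3$. The monodromy on $T$ is absolutely irreducible, so it cannot be finite. By Deligne's theorem~\cite[Th\'eor\`eme~4.4.1]{Deligne}, an infinite monodromy group of a Lefschetz pencil of even fibre dimension is Zariski dense in $\mathrm O(T)$. Monodromy fixes $A$ and all curve classes, and it preserves Gromov--Witten invariants. The claim follows.
\end{proof}

In particular, $A$ is closed under $\star$ for $t\in A$. Let $R_A\subset R_X$ be the subring of series independent of the coordinates on $T$, and let $K_A$ be an algebraic closure of its fraction field. The blocks of $A\otimes K_A[[z]]$ are the \emph{ambient blocks}.

\section{Deformation in the vanishing directions}

Fix $w\in T$ with $(w,w)=1$. Let $T'$ be its orthogonal complement in $T$, and let $U=A\oplus\CC w$. We restrict the parameter to $U$, writing $\rho$ for the coordinate along $w$. We work over the field $P$ of Puiseux series in $\rho$ with coefficients in $K_A$, with $\val\rho=1$. The derivations along $A$, and $\rho\partial_\rho$, do not decrease valuations.

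By Proposition~\ref{prop:monodromy}, the potential $F$ depends on $t_T\in T$ only through $\sigma=\frac12(t_T,t_T)$. Let $u$ be the restriction of $\partial F/\partial\sigma$ to $U$, let $\lambda=du$, and let $\Theta\in U\otimes P$ be the gradient of $u$. Taking third derivatives shows that $U\otimes P$ is a subalgebra, and that
\begin{equation}\label{eq:products}
a\star y=\lambda(a)y,\qquad y\star y'=(y,y')\Theta\qquad(a\in U,\ y,y'\in T').
\end{equation}
Hence $\lambda$ is a character of $U\otimes P$. For orthonormal $y,y'\in T'$ we have $\Theta\star y'=y\star(y\star y')=0$, so
\[
(\Theta,\Theta)=\lambda(\Theta)=0.
\]
The local factors of $H(X)\otimes P$ are thus those of $U\otimes P$, with $T'$ added to the factor of $\lambda$. Similarly, at $\rho=0$ they are those of $A\otimes K_A$, with $T$ added to the factor of the reduction of $\lambda$.

Let $\mathsf H$ be the Hessian of $u$ in the linear coordinates on $U$. Differentiating $\partial_\rho F=\rho u$ twice gives
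\begin{equation}\label{eq:hess}
\rho\,\mathsf H(a,b)=(a\star b,w)-(w,a)\lambda(b)-(w,b)\lambda(a).
\end{equation}

\begin{proposition}[No splitting]\label{prop:nosplit}
Let $A_0$ be a local factor of $A\otimes K_A$ of dimension at least three. Exactly one character of $U\otimes P$ reduces at $\rho=0$ to the character of $A_0$.
\end{proposition}

\begin{proof}
Let $U_0$ be the direct factor of $U\otimes K_A[[\rho]]$ that lifts the local factor containing $A_0$. Suppose that $U_0\otimes P$ has two characters $\lambda'\ne\lambda''$.

Let $\Theta'$ and $\Theta''$ be their duals under the pairing. We have $a\star\Theta'=\lambda'(a)\Theta'$ for all $a$, so $\Theta'$ spans an ideal in the local factor of $\lambda'$. In particular $(\Theta',\Theta'')=0$, and $(\Theta',\Theta')\ne0$ only if this factor has dimension one.

By Lemma~\ref{lem:char}, the function $h=\lambda'(\Eu)-\lambda''(\Eu)$ is nonzero and has gradient $\Theta'-\Theta''$. Its valuation $\kappa$ is positive, so $\val\partial_\rho h=\kappa-1$. Its derivatives along $A$ have valuation at least $\kappa$. Therefore
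\begin{equation}\label{eq:nu}
\nu:=\frac{\Theta'-\Theta''}{\partial_\rho h}\quad\text{satisfies}\quad\val(\nu-w)\ge1.
\end{equation}
Since $\nu\in U_0\otimes P$, the reduction of $U_0$ contains $w$. So $\lambda$ is a character of $U_0\otimes P$, and $U_0$ has rank $\dim A_0+1$.

We may now take $\lambda''=\lambda$. As $(\nu,\nu)\ne0$ and $(\Theta,\Theta)=0$, the factor of $\lambda'$ has dimension one. There is no third character, because it would give a second vector as in~\eqref{eq:nu} orthogonal to $\nu$. Hence the local factor $U_\lambda$ of $\lambda$ has dimension $\dim A_0\ge3$.

Let $e$ be the unit of $U_\lambda$ and $\mathfrak m\ni\Theta$ its maximal ideal. The nonzero module $\mathfrak m/P\Theta$ has nonzero socle. So there is $a\in\mathfrak m\setminus P\Theta$ with $a\star\mathfrak m\subset P\Theta$. Pairing with $1$ gives
\begin{equation}\label{eq:socle}
a\star b=(a,b)\Theta\qquad\text{for all }b\in\ker\lambda.
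\end{equation}
Subtracting a multiple of $\Theta$, we may assume that $a\in\{1,\Theta,\nu\}^\perp$. The vectors $1,\Theta,\nu$ are integral, and their Gram determinant is a unit. The pairing on the integral vectors of their orthogonal complement is therefore unimodular. After scaling $a$, we can find $b$ in this complement such that $a$ and $b$ are integral and $(a,b)=1$. Both vectors lie in $\ker\lambda\cap\ker\lambda'$.

Let $\mathsf H'$ be the Hessian of $\lambda'(\Eu)$. Differentiate the identity saying that $\lambda'$ is multiplicative, and use the symmetry of the fourth derivatives of $F$. This shows that $\mathsf H'(c_1,c_2\star c_3)$ is symmetric in $c_1,c_2,c_3\in\ker\lambda'$. Hence
\[
\mathsf H'(a,b)=\mathsf H'(e,a\star b)=\mathsf H'(e,\Theta)=-\mathsf H(e,\Theta')=\lambda'(w)/\rho.
\]
The third equality is the derivative of $(\Theta',\Theta)=0$ along $e$, and the last is~\eqref{eq:hess}. Equations~\eqref{eq:hess} and~\eqref{eq:socle} also give $\mathsf H(a,b)=\lambda(w)/\rho$. Thus
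\[
\operatorname{Hess}(h)(a,b)=\partial_\rho h/\rho,
\]
which has valuation $\kappa-2$. But $a$ and $b$ are integral and orthogonal to $\nu$, so their $w$-components have valuation at least one. The left side therefore has valuation at least $\kappa$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:transfer}
If some ambient block has rank at least three and is not unipotent, then $b(X)>0$.
\end{corollary}

\begin{proof}
Let $A_0$ be the corresponding local factor. Lift the local factor of $H(X)\otimes K_A$ containing $A_0$ to $K_A[[\rho]]$. By Lemma~\ref{lem:char} and the splitting lemma, it lifts further to a $z\nabla$-stable summand $C$ of $H(X)\otimes K_A[[\rho,z]]$. By Proposition~\ref{prop:nosplit}, $\Eu\star$ has a single eigenvalue on $C/zC$. So $C$ becomes a block over $P$, of rank at least three.

If this block were unipotent, then~\eqref{eq:unip} would hold on $C$, and hence on $C/\rho C$. This is impossible, because the given ambient block is a direct summand of $C/\rho C$.

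Finally, over an algebraically closed field, an element of $\mathrm O(T)$ carries the generic vector $t_T$ to $\rho w$, where $\rho^2=(t_T,t_T)$. It commutes with $\mu$ and intertwines the quantum products. The substitution $\rho\mapsto(t_T,t_T)^{1/2}$ is injective on our series. Thus the connection over $P$ and the connection over $\operatorname{Frac}R_X$ have the same blocks, up to extension of the coefficient field.
\end{proof}

\section{The fourfold obstruction}

The obstruction below is a form of the exponent criterion of~\cite{CCKKM}, with all even classes as parameters, as in~\cite{Cai}. We derive it from Iritani's theorem.

\begin{proposition}[Additivity]\label{prop:additive}
Let $\widetilde V$ be the blowup of $V$ along a connected smooth centre $Z$ of codimension $c\ge2$. Then $b(\widetilde V)=b(V)+(c-1)b(Z)$.
\end{proposition}

\begin{proof}
We use~\cite[Theorem~5.18]{IriBlowup}, as restated in~\cite{IriNotes}. It gives a parity-preserving isomorphism, commuting with $\nabla$, between the quantum $D$-module of $\widetilde V$ and the sum of one pullback of that of $V$ and $c-1$ pullbacks of that of $Z$. The isomorphism is defined over a graded completion of $\CC[z,\mathfrak q^{\pm1/\mathfrak s},Q,\tilde t\,]$, for a positive integer $\mathfrak s$. The pullbacks have the following form.
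\begin{itemize}
\item The Novikov rings of $\widetilde V$ and $V$ embed in this ring. The monomial of a curve class $\beta$ on $Z$ maps to the monomial of its image in $V$, times a power of $\mathfrak q$.
\item The parameter of the $j$-th summand is $s_j^\circ+s_j$, where $s_j^\circ$ is a homogeneous Laurent polynomial in $\mathfrak q^{1/\mathfrak s}$. The $s_j$ together form a system of formal coordinates equivalent to $\tilde t$.
\end{itemize}
Set the odd parameters to zero and take even parts. We obtain an isomorphism over $\Omega[[z]]$, where $\Omega$ is an algebraic closure of the fraction field of $\CC[\mathfrak q^{\pm1/\mathfrak s}][[Q,\tilde t\,]]$.

The maps from $R_{\widetilde V}$, $R_V$ and $R_Z$ to $\Omega$ are injective. For $R_{\widetilde V}$ this is immediate. For the other two, only finitely many effective classes $\beta$ have a given image in $V$. Their exponentials $\exp(\beta\cdot s_j^{(2)})$ are linearly independent over polynomials in the remaining coordinates, and translation is injective on polynomials.

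Different summands have no common eigenvalue. Indeed, differentiation along the unit coordinate of $s_j$ takes the value $1$ on the eigenvalues of the $j$-th summand and $0$ on the others. The blocks of $\widetilde V$ are therefore those of $V$, together with $c-1$ copies of those of $Z$.
\end{proof}

\begin{theorem}[Fourfold obstruction]\label{thm:obstruction}
A smooth projective rational fourfold $V$ has $b(V)=0$.
\end{theorem}

\begin{proof}
Points and curves have even cohomology of dimension at most two, so $b=0$ for them. Hence $b$ is a birational invariant of surfaces. On $\PP^n$, and on $C\times\PP^1$ for a curve $C$ of positive genus, small quantum multiplication by $c_1$ has eigenvalues of multiplicity at most two. Generic multiplicities are no larger, so $b=0$ in these cases.

Every remaining surface is birational to a surface $S$ with $K_S$ nef. By the dimension axiom, $(\Eu-t_0)\star$ then strictly raises degree, so there is a single block $B$. Let $L$ be the lattice spanned by $1$, $z^{-1}H^2(S)$ and $z^{-2}H^4(S)$. We have
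\[
B\subset L\subset z^{-2}B,\qquad \nabla_BL\subset L,\qquad(\nabla_B+1)^3L\subset zL.
\]
The operator in~\eqref{eq:unip} thus maps $L$ into $z^{n+2}L\subset z^nB$, and $b(S)=0$.

By weak factorization~\cite{AKMW} and Proposition~\ref{prop:additive}, $b$ is a birational invariant of fourfolds. It vanishes on $\PP^4$.
\end{proof}

\section{Ambient quantum cohomology}

It remains to find an ambient block as in Corollary~\ref{cor:transfer}. In this section $\phi_a$ and $t_a$ refer to $Y$.

\subsection{Quantum Lefschetz}
Introduce a variable $x$ by replacing $Q^\beta$ with $x^{D\cdot\beta}Q^\beta$. On $Y$, write
\[
D\star\phi_a=\sum_{m,b}x^mC^m_{ab}\phi_b,\qquad \Eu\star\phi_a=\sum_{m,b}x^mE^m_{ab}\phi_b,
\]
and put $C(x)=\sum x^mC^m$ and $E(x)=\sum x^mE^m$. We set $t_0=0$ after taking any derivatives. The coefficients then lie in an algebraic closure $k$ of the fraction field of $\CC[[Q,t]]/(t_0)$. Since $K_Y+\tau D$ is nef, the dimension axiom gives
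\begin{equation}\label{eq:weight}
C^m_{ab}\ne0\quad\Longrightarrow\quad \tau m+|b|\ge|a|+1.
\end{equation}
Equality holds exactly for the terms with $(K_Y+\tau D)\cdot\beta=0$ and no insertion of $t'$.

For $V=X$ or $Y$, let $M_V(t)=e^{t/z}+O(Q)$ be the inverse of the standard fundamental solution of the quantum connection. With $\deg\phi_a=|a|\phi_a$, it satisfies
\begin{gather*}
z\partial_aM_V=M_V\circ(\phi_a\star),\qquad (zx\partial_x+D)\circ M_V=M_V\circ(zx\partial_x+D\star),\\
(z\partial_z-z^{-1}c_1(V)+\deg)\circ M_V=M_V\circ(z\partial_z-z^{-1}\Eu\star{}+\deg).
\end{gather*}
Let $\Gamma$ multiply the coefficient of $x^m$ by $\prod_{j=1}^m(D+jz)$. We use the quantum Lefschetz theorem of Coates--Givental~\cite[Theorem~2]{CG}, restricted to $X$ by~\cite{KKP} (see also~\cite[\S2]{IriPeriods}). It states that
\begin{equation}\label{eq:QL}
\iota^*\,\Gamma M_Y(t)1=M_X(\hat t\,)\,v
\end{equation}
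for some $\hat t\in A[[Q,t]]$ and $v\in A[z][[Q,t]]$, with $\hat t\equiv\iota^*t$ and $v\equiv1$ modulo $Q$.

The substitution of $\hat t$ is injective on the series in $R_A$ that do not involve the unit coordinate, as one sees from the lowest power of $x$. So the blocks of $A$ at $\hat t$, over an algebraic closure $K$ of $k((x))$, are the ambient blocks with shifted eigenvalues.

From now on the product on $A$ is taken at $\hat t$. Put $p_a=\partial_a\hat t$, $p=\iota^*D+x\partial_x\hat t$ and $v_a=(z\partial_a+p_a\star)v$. On $\cA=A\otimes k[[x,z]]$, consider the operators
\[
\theta=zx\partial_x+p\star,\qquad \zeta=z(\nabla+2).
\]
Differentiating~\eqref{eq:QL} gives $\iota^*\Gamma M_Y\phi_a=M_X(\hat t\,)v_a$. Directly from its definition, $\Gamma$ commutes with $zx\partial_x+D$ and satisfies
\[
\Gamma x=(zx\partial_x+D)\,x\,\Gamma,\qquad (z\partial_z+\deg)\Gamma=\Gamma(z\partial_z+\deg+x\partial_x).
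\]
Since $c_1(X)=\iota^*(c_1(Y)-D)$, the equations for $M_Y$ become
\begin{align}
\theta v_a&=\sum_{m,b}(\theta x)^mC^m_{ab}v_b,\label{eq:R1}\\
\zeta v_a&=(z|a|+\theta)v_a-\sum_{m,b}(\theta x)^mE^m_{ab}v_b.\label{eq:R2}
\end{align}
Here $(\theta x)^m=x^m(\theta+z)\cdots(\theta+mz)$. The $v_a$ generate $\cA$, because $v_a\equiv\iota^*\phi_a$ modulo $x$.

By a \emph{$\theta$-module} we mean an $x$-adically complete and separated $k[[x,z]]$-module with an additive operator $\theta$ satisfying $\theta(gn)=z(x\partial_xg)n+g\theta n$.

\begin{lemma}\label{lem:universal}
The free $k[[x,z]]$-module $N$ on symbols $n_a$ has a unique $\theta$-module structure for which the $n_a$ satisfy~\eqref{eq:R1}. If elements $s_a$ of a $\theta$-module $\cS$ satisfy~\eqref{eq:R1}, then the linear map $f\colon n_a\mapsto s_a$ commutes with $\theta$.
\end{lemma}

\begin{proof}
The right side of~\eqref{eq:R1} modulo $x^{j+1}$ depends only on $\theta$ modulo $x^j$. This defines $\theta$ recursively. For the same reason, if the linear map $\theta f-f\theta$ has image in $x^j\cS$, then it has image in $x^{j+1}\cS$.
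\end{proof}

Define $\zeta$ on $N$ by~\eqref{eq:R2} and the Leibniz rule for $z^2\partial_z$. The surjection $\pi\colon N\to\cA$, $n_a\mapsto v_a$, then commutes with $\theta$ and $\zeta$.

\subsection{The zero eigenvalue}

\begin{proposition}[Rank of the zero block]\label{prop:rank}
The block $B_0$ of $A\otimes K[[z]]$ with eigenvalue $0$ has rank at least $b_2+2\ge3$.
\end{proposition}

\begin{proof}
Let $\chi=\dim H(Y)$, and let a variable $\xi$ act on $N/zN$ as $\theta$. By~\eqref{eq:R1}, this module is a quotient of the $k[\xi][[x]]$-module presented by the matrix $\xi-C(x\xi)$. Reduction modulo $x$ shows that the latter is generated by $\chi$ elements over $k[[x]]$. The two modules are therefore equal. Comparing Fitting ideals, the characteristic polynomial of $\theta$ on $N/zN$ is $\det(\xi-C(x\xi))$ up to a unit.

By~\eqref{eq:weight}, this determinant is a sum of multiples of terms $\xi^{\chi-j}(x\xi)^m$ with $\tau m\ge j$. So it vanishes at $\xi=0$ to order at least $\chi/\tau>\chi/2$. By~\eqref{eq:dims}, the generalized kernel of $p\star$ on $A\otimes K$ has dimension greater than $\chi/2-b_4=1+b_2$.

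It remains to show that a character $\lambda$ with $\lambda(p)=0$ has $\lambda(\Eu)=0$. Apply $\iota^*\Gamma$ to $z\partial_aM_Y\phi_b=M_Y(\phi_a\star\phi_b)$, cancel $M_X(\hat t\,)$, set $z=0$, and cancel the unit $v|_{z=0}$. Every quantum correction acquires a factor $xp$. Thus $\phi_a\mapsto\lambda(p_a)$ is multiplicative for the cup product, and $\lambda(p_a)=0$ for $|a|>0$. Now take $a=0$ and $z=0$ in~\eqref{eq:R2}. As $t_0=0$, this gives $\lambda(\Eu)=0$.
\end{proof}

We next solve the differential equations of $Y$ in negative powers of $x$. Let $\Psi$ be the space of vectors $\psi=(\psi_a)$ of formal series
\[
\psi_a=\sum_{j\ge1}\ \sum_{\gamma\in\tau+\ZZ}\psi_{a,j,\gamma}\,x^{-j}z^\gamma,\qquad\psi_{a,j,\gamma}\in k,
\]
in which every term has nonnegative \emph{weight} $\gamma-\tau j-|a|\in\frac1d\ZZ$. Multiplication by $x$ is followed by discarding nonnegative powers of $x$.

\begin{lemma}\label{lem:solution}
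There is a nonzero $\psi\in\Psi$ annihilated by both
\[
\mathbf D=x\partial_x-z^{-1}C(x)\quad\text{and}\quad\mathbf Z=z\partial_z-\operatorname{diag}(|a|)+z^{-1}E(x).
\]
\end{lemma}

\begin{proof}
These operators commute by flatness, and they do not decrease weights. We have
\[
\Eu-\tau D=-(K_Y+\tau D)+\sum_{|a|\ge2}(1-|a|)t_a\phi_a.
\]
By the dimension and divisor axioms, the weight-preserving part of $z^{-1}(E-\tau C)$ is the matrix of cup product with $-(K_Y+\tau D)/z$. Hence $\mathbf G=\mathbf Z+\tau\mathbf D$ acts on the graded piece of weight $n$ as $n$ plus an operator with vanishing sixth power. So $\mathbf G$ is invertible on series of positive weight, and $\ker\mathbf G^6$ projects isomorphically onto the piece $\Psi_0$ of weight zero. It suffices to show that the operator induced by $\mathbf D$ on $\Psi_0$ has nonzero kernel. Indeed, $\ker\mathbf D\cap\ker\mathbf G^6$ is then nonzero, and it contains a nonzero vector killed by $\mathbf G$.

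Let $\overline C(x)=\sum x^m\overline C{}^m$ consist of the terms for which equality holds in~\eqref{eq:weight}. It is a polynomial in $x^d$, and $\overline C{}^0$ is nilpotent. We need a nonzero sequence of vectors $f(s)$, indexed by $s=-1,-1-d,-1-2d,\dots$, such that
\begin{equation}\label{eq:recursion}
(s-\overline C{}^0)f(s)=\sum_{m\ge1}\overline C{}^mf(s-m).
\end{equation}
Grouping consecutive terms, write this as $\mathbf f(s)=J(s)\mathbf f(s-d)$, where $J(s)$ is a matrix over $k(s)$ whose only finite pole is at $0$. The images of the products $J(s)J(s-d)\cdots J(s-nd)$ over $k(s)$ stabilize to a subspace $I(s)$, and $J(s)$ maps $I(s-d)$ isomorphically onto $I(s)$.

Suppose that $I\ne0$. These isomorphisms specialize at all sufficiently negative integers, and give a nonzero solution for $s\ll0$. The recursion extends it up to $s=-1$.

Suppose instead that $I=0$. Then the Frobenius method for $x\partial_x\Phi=\overline C(x)\Phi$ terminates, and gives a fundamental solution with entries in $k[x,\log x]$. Some monic polynomial in $x\partial_x$, of degree $n$ say, annihilates it. After conjugation by $\operatorname{diag}(x^{|a|/\tau})$, the matrix expressing $(x\partial_x)^j\Phi$ in terms of $\Phi$ is $x^{j/\tau}\overline C(1)^j$ plus lower powers of $x$. Hence $\overline C(1)^n=0$.

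Choose an extremal ray $R$ on which $K_Y+\tau D$ vanishes. As $\gcd(r,d)=1$, an integral combination $H$ of $K_Y$ and $D$ satisfies $-K_Y\equiv rH$ and $D\equiv dH$ on $R$. Adding a pullback from the contraction of $R$, we may take $H$ ample. In $\overline C(1)$, set to zero all $Q^\beta$ with $\beta\notin R$. The result is the matrix of $d\,H\star_R$ plus cup product with $D-dH$, where $\star_R$ is the small quantum product that counts only classes in $R$. The two summands commute, so $H\star_R$ is nilpotent. This contradicts Proposition~\ref{prop:ray}.
\end{proof}

\begin{proposition}[A fractional exponent]\label{prop:exponent}
The block $B_0$ is not unipotent.
\end{proposition}

\begin{proof}
Let $\cS$ be the space of formal series over $k$ in the monomials $x^sz^\gamma$ with
\[
s\in\ZZ,\qquad\gamma\in\tau+\ZZ,\qquad\gamma\ge0,\qquad\gamma+(\tau-1)s\ge0.
\]
Since $\tau>1$, this is a $\theta$-module for $\theta=zx\partial_x$, contained in $z^{\tau-1}K[[z]]$. Put $\zeta=z^2\partial_z$ on $\cS$, and define
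\[
\Gamma^-(x^{-j}z^\gamma)=\frac{(-1)^j}{(j-1)!}\,x^{-j}z^{\gamma-j}\qquad(j\ge1).
\]
This operator commutes with $\theta$ and satisfies $z\partial_z\Gamma^-=\Gamma^-(z\partial_z+x\partial_x)$. It also satisfies $\Gamma^-x=\theta x\Gamma^-$, where both sides vanish for $j=1$. For $\psi$ as in Lemma~\ref{lem:solution}, the elements $s_a=\Gamma^-\psi_a\in\cS$ therefore satisfy~\eqref{eq:R1} and~\eqref{eq:R2}. By Lemma~\ref{lem:universal}, they define a nonzero map $f\colon N\to\cS$ commuting with $\theta$ and $\zeta$.

We claim that $f$ factors through $\cA$. Choose the basis of $H(Y)$ so that it contains a basis $\{\phi_c\}$ of $\ker\iota^*$. Then $D\cup\phi_c=0$, so by~\eqref{eq:R1} the element
\[
n'_c=n_c-x\sum_{m\ge1,\,b}(\theta x)^{m-1}C^m_{cb}n_b
\]
is killed by $\theta$. Its image $\pi(n'_c)$ is divisible by $x$. This image is zero, since $\theta$ acts on its lowest coefficient by the injective operator $mz+\iota^*D$, with $m\ge1$. Reduction modulo $x$ now shows that the $n'_c$ form a basis of $\ker\pi$.

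The series $g_c=f(n'_c)$ are killed by $\theta$, so they are independent of $x$. The operator $\zeta$ preserves $\ker\pi$. Modulo $x$, equation~\eqref{eq:R2} expresses $\zeta n'_c$ as $z|c|n'_c$ plus basis elements of higher degree. Apply $f$ and take coefficients of $x^0$. By descending induction on $|c|$ we obtain $(z\partial_z-|c|)g_c=0$, and hence $g_c=0$ because $\tau\notin\ZZ$. This proves the claim.

Extending scalars gives a nonzero $K[[z]]$-linear map
\[
\ell\colon A\otimes K[[z]]\longrightarrow z^{\tau-1}K[[z]],\qquad \ell\circ\nabla=(z\partial_z-2)\circ\ell.
\]
On a block with nonzero eigenvalue, $z\nabla$ is surjective, while $z(z\partial_z-2)$ raises the order in $z$. So $\ell$ vanishes on such a block, and $\ell(\beta_0)\ne0$ for some $\beta_0\in B_0$. If $B_0$ were unipotent, then
\[
\prod_{j=-1}^n(z\partial_z-2-j)^3\,\ell(\beta_0)
\]
would have order at least $n$ for every $n$. But its order equals that of $\ell(\beta_0)$, since no exponent is an integer. This is a contradiction.
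\end{proof}

\begin{theorem}[Irrationality]\label{thm:main}
Let $Y$ be a smooth complex projective fivefold, and let $X\subset Y$ be a smooth very ample divisor. If $K_Y+2X$ is ample, then $X$ is irrational, and so is every smooth projective deformation of $X$.
\end{theorem}

\begin{proof}
As in Section~\ref{sec:geometry}, we may assume that $X$ is rationally connected. Propositions~\ref{prop:rank} and~\ref{prop:exponent} give an ambient block of rank at least three that is not unipotent. So $b(X)>0$ by Corollary~\ref{cor:transfer}. Since $b$ is deformation invariant, Theorem~\ref{thm:obstruction} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (1), let $H$ be the hyperplane class. Then $K_Y+6H$ is ample unless $(Y,H)=(\PP^5,\OO(1))$~\cite[\S7.2]{BS}. In (2), we may deform to a general member. It is a cubic section of a smooth Fano fivefold of index four, or a quadric section of one of index three. Part (3) is immediate.
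\end{proof}

\appendix

\section{Quantum multiplication along an extremal ray}

\begin{proposition}\label{prop:ray}
Let $Y$ be a smooth projective fivefold with $h^{2,0}(Y)=0$. Let $R$ be an extremal ray, and let $H$ be an ample divisor with $-K_Y\equiv rH$ on $R$ for an integer $r\ge3$. Then $H\star_R$ is not nilpotent.
\end{proposition}

\begin{proof}
This is clear for $\PP^5$, so assume $Y\not\cong\PP^5$. Then $R$ contains a rational curve of anticanonical degree at most five, and such curves cover $Y$ if the contraction has fibre type. This follows from Mori's bound and the Ionescu--Wi\'sniewski inequality~\cite[Chapter~6]{BS}, and from~\cite{CMSB} when the contraction is to a point. These curves have $H$-degree one. We call them \emph{lines}, and denote their class by $l$. In particular $r\le5$.

Let $F$ be the moduli space of unpointed stable maps of class $l$. It has virtual dimension $r+2$. Let $F_i$ be a component, and let $E_i\subset Y$ be the locus that it sweeps out. By bend-and-break, only finitely many lines join two distinct points. Hence
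\[
r+2\le\dim F_i\le2\dim E_i-2,
\]
and $\dim E_i\ge4$. If $E_i=Y$, the general line of $F_i$ is free and $\dim F_i=r+2$. So a component can have excess dimension only if $r=3$, $E_i$ is a divisor, and two general points of $E_i$ are joined by a line. In that case $E_i$ is contracted to a point, and $H^4\cdot E_i=1$ by~\cite[V.2.9]{Kollar}. The virtual class of $F$ is a positive combination of the components of expected dimension, plus a class supported on the excess components.

Write $H\star_R=H\cup{}+q\Phi+O(q^2)$, where $q=Q^l$ and
\[
\Phi(\alpha)=\ev_{2*}\bigl(\ev_1^*\alpha\cap[\overline M_{0,2}(Y,l)]^{\mathrm{vir}}\bigr).
\]
The operator $\Phi$ is self-adjoint and lowers complex degree by $r-1$. Let $e_j$ be the trace of $\alpha\mapsto\Phi(H^{r-1}\alpha)$ on $H^{2j}(Y)$. Then
\[
\Tr\bigl((H\star_R)^r\bigr)=rq\sum_{j=0}^{6-r}e_j,\qquad e_j=e_{6-r-j}.
\]
The sum is thus a combination of $e_0$ and $e_1$ with positive coefficients.

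We have $\Phi(H^{r-1})=e_0\cdot1$. The number $e_0$ is positive if lines cover $Y$, and zero otherwise. A class $\alpha\in H^2(Y)$ with $\alpha\cdot l=0$ is pulled back from the contraction, so $\Phi(H^{r-1}\alpha)=e_0\alpha$. Therefore
\[
e_1=(b_2(Y)-1)e_0+\Delta\cdot l,\qquad\Delta=\Phi(H^r).
\]
A component of expected dimension contributes an effective divisor class to $\Delta$, which is a positive multiple of $E_i$ when $E_i$ is a divisor. An excess component contributes some multiple of $E_i$.

Suppose that the contraction has fibre type. Then $e_0>0$, and effective divisors have nonnegative degree on $l$. If the base has positive dimension, each excess component has $E_i\cdot l=0$. If the base is a point, there is no excess component. Indeed, in that case $\operatorname{Pic}Y=\ZZ H$, and for $r=3$ the genus formula shows that $H^5=(K_Y+4H)\cdot H^4$ is even, which excludes $H^4\cdot E_i=1$. Thus $e_1\ge0$, and the trace is nonzero.

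Suppose that the contraction is birational. Then $e_0=0$, and every $E_i$ is the exceptional divisor $E$, which has $E\cdot l<0$. If there is no excess component, then $\Delta$ is a positive multiple of $E$. Otherwise $r=3$, the divisor $E$ is contracted to a point, and $H^4\cdot E=1$. A divisor contracted to a point by such a ray is either a quadric of $H$-degree two, or $\PP^4$ with normal bundle $\OO(-2)$~\cite[\S7.5]{BS}. So we are in the second case. Then $F=\Gr(2,5)$, and its obstruction bundle has fibre $H^1(\OO_{\PP^1}(-2))$ and first Chern class $-\sigma_1$. This gives $\Delta=-E$. In both cases $e_1\ne0$, and the trace is again nonzero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem{ACGGKM} B. Alexeev, L. F. Cavenaghi, G. Galindo, B. Georgiev, L. Katzarkov, P. A. Muniz Martins, \emph{On the atomic decomposition of complete intersection in flag varieties}, arXiv:2609.21914.

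\bibitem{BS} M. Beltrametti, A. Sommese, \emph{The adjunction theory of complex projective varieties}, de Gruyter, 1995.

\bibitem{BFGMP} V. Benedetti, A. Fay, J. Gu\'er\'e, L. Manivel, N. Perrin, \emph{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.

\bibitem{BMP} V. Benedetti, L. Manivel, N. Perrin, \emph{Quantum cohomology and irrationality of Gushel--Mukai fourfolds}, arXiv:2603.17487.

\bibitem{Cai} J. Cai, \emph{The quartic threefold is symplectically irrational}, arXiv:2605.29143.

\bibitem{CCKKM} L. Carazolli, L. F. Cavenaghi, L. Katzarkov, M. Kontsevich, P. A. Muniz Martins, \emph{A quantum connection approach to rationality}, arXiv:2610.06669.

\bibitem{CKK} L. F. Cavenaghi, L. Katzarkov, M. Kontsevich, \emph{$9\frac12$ lectures in atom theory}, arXiv:2612.15096.

\bibitem{CKPZ} L. F. Cavenaghi, L. Katzarkov, D. Pomerleano, Z. Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

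\bibitem{CMSB} K. Cho, Y. Miyaoka, N. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002), 1--88.

\bibitem{CG} T. Coates, A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007), 15--53.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{Fay} A. Fay, \emph{Quantum cohomology and irrationality of K\"uchle fourfolds}, arXiv:2611.21576.

\bibitem{HPT} B. Hassett, A. Pirutka, Yu. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. 220 (2018), 341--365.

\bibitem{Hu} X. Hu, \emph{Big quantum cohomology of Fano complete intersections}, arXiv:1501.03683.

\bibitem{IriPeriods} H. Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011), 2909--2958.

\bibitem{IriBlowup} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

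\bibitem{IriNotes} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{KKP} B. Kim, A. Kresch, T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003), 127--136.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Wasow} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.

\end{thebibliography}

\end{document}
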